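\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\pa}{\partial}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\til}{\widetilde}
\newcommand{\ha}{\widehat}
\newcommand{\ux}{\underline{x}}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

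\begin{document}
\title{The exact law of the boundary Minkowski content of a CLE$_\kappa$ loop}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\kappa\in(4,8)$, and consider the outermost loop around the origin of a CLE$_\kappa$ in the unit disc. Let $L$ be the $(2-\frac8\kappa)$-dimensional Minkowski content of its intersection with the unit circle. We determine the joint law of $L$ and the conformal radius of the loop, with all constants explicit. The moment generating function is given by a connection coefficient of the equation $\chi''=(p^2+\lambda e^{4y/\kappa}-e^y)\chi$. For $\kappa=6$, the value that describes critical percolation, $L$ has the law of $3\Gamma(\frac23)(2\max\{\mathcal N,0\})^{2/3}$, where $\mathcal N$ is a standard normal variable. For the proof we find explicit formulas, for every $n$, for the $n$-point boundary Green's functions of the loop and of chordal SLE$_\kappa$ on one boundary arc. We then show that their integrals over the circle lead to the quantum Wronskian relation of Bazhanov, Lukyanov and Zamolodchikov.
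\end{abstract}

\tableofcontents

\section{Introduction}
Interfaces of critical planar lattice models are described in the scaling limit by the Schramm-Loewner evolution SLE$_\kappa$, and the collection of all interfaces by the conformal loop ensemble CLE$_\kappa$. See \cite{Law,She} for background. For $\kappa\in(4,8)$ these curves touch the boundary of the domain in a Cantor set of dimension $d=2-\frac8\kappa$ (\cite{AS1}).

The size of such a random fractal is measured by its Minkowski content, the continuum counterpart of a count of lattice sites. The content is known to exist for the SLE curve (\cite{LR}), for its intersection with the boundary (\cite{Law-real}), and for CLE gaskets (\cite{MY}). Zhan \cite{Zhan} constructed the boundary Minkowski content measure of SLE$_\kappa(\underline\rho)$, proved that it is conformally covariant, and identified it for SLE$_\kappa$ with the measure of Alberts and Sheffield \cite{AS2}.

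Much less is known about the distributions of these random variables. The content of the SLE curve in a bounded set has finite moments (\cite{RZ}), and exponential integrability was proved recently (\cite{Zhan-exp}). Exact laws are known for conformal radii of CLE loops (\cite{SSW,ASYZ}), and for many lengths measured in the random geometry of Liouville quantum gravity. To our knowledge, no exact law has been obtained for the Euclidean Minkowski content of an SLE or CLE set of non-integer dimension.

This paper obtains such a law. Let $\kappa\in(4,8)$, and let $\ell_0$ be the outermost loop around $0$ of a CLE$_\kappa$ in the unit disc $\D$. Let $L$ be the $d$-dimensional Minkowski content of $\ell_0\cap\pa\D$. Let $R$ be the conformal radius, seen from $0$, of the component of $\D\setminus\ell_0$ that contains $0$. The answer involves the equation
\begin{equation}\label{ODE-intro}
\chi''(y)=(p^2+\lambda e^{4y/\kappa}-e^y)\chi(y).
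\end{equation}
Let $\chi_{\pm p}$ be its series solutions that behave like $e^{\pm py}$ at $-\infty$, and put
\begin{equation}\label{E-def}
\E_p(\lambda)=\lim_{y\to+\infty}\big(e^{y/2}\chi_p(y)\chi_{-p}(y)+e^{-y/2}\chi_p'(y)\chi_{-p}'(y)\big).
\end{equation}
Our main result, Theorem \ref{main}, states that for all $\lambda\in\R$ and $\theta\ge0$,
\[
\EE\big[R^\theta(e^{\lambda L/c_\kappa}-1)\big]=-2\cos\Big(\frac{4\pi}\kappa\Big)\Big(\frac{\sin(2\pi p)}{2p}\,\E_p(\lambda)-\cos(2\pi p)\Big),
\]
where
\begin{equation}\label{p-c}
p=\frac{\sqrt{(\kappa-4)^2-8\kappa\theta}}{2\kappa},\qquad c_\kappa=\frac{2^{8/\kappa-1}\,\Gamma(4/\kappa)}{\Gamma(12/\kappa-1)}.
\end{equation}
For $\kappa=6$ and $\theta=0$, (\ref{ODE-intro}) reduces to Airy's equation, and we find that $L^{3/2}$ is the positive part of a centered Gaussian variable (Corollary \ref{cor-6}). The limit $\lambda\to-\infty$ gives a new proof, without Liouville quantum gravity, of the formula of Ang, Sun, Yu and Zhuang \cite{ASYZ} for the probability that $\ell_0$ touches the circle (Corollary \ref{cor-touch}).

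The proof computes every moment of $L$. By the $n$-point Green's function we mean the density of the $n$-th moment measure of the boundary content. For chordal SLE, closed formulas for one and two points appear in \cite{SZ,Law-real}. The existence of the $n$-point function as a limit of rescaled probabilities was proved in \cite{FZ}. Jokela, J\"arvinen and Kyt\"ol\"a \cite{JJK} predicted that it is a linear combination of Coulomb gas integrals, with coefficients found by a quantum group calculation. Four-point boundary functions of CLE were computed in \cite{Cai}. We show that for chordal SLE with all points on one side, and for the loop $\ell_0$, the Green's function is a single Coulomb gas integral, with one vertical contour in each gap between consecutive points. Such integrals originate in \cite{DF}, and their use for SLE martingales is standard (cf.\ \cite{Dub}).

Equation (\ref{ODE-intro}) comes from integrable field theory. Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ1,BLZ2} defined $Q$-functions by integrating a Coulomb gas over a circle, and derived product formulas and the quantum Wronskian relation for them. Dorey and Tateo \cite{DT} discovered that such functions are spectral determinants of Schr\"odinger operators. Our identification of the differential equation follows the idea of \cite{BLZ3} that the Wronskian relation has only one solution with the right analytic properties. A link between these methods and boundary contacts of polymers was proposed in \cite{FS}. We use none of these works as an input: the identities that we need are proved below by contour integration.

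Section \ref{S2} collects facts about SLE and CLE and introduces the integrals. The Green's functions are identified for chordal SLE in Section \ref{S3} and for the loop in Section \ref{S4}. In Section \ref{S5} we integrate them over the circle. Section \ref{S6} contains the main theorem and its corollaries.

\section{Preliminaries}\label{S2}
We fix $\kappa\in(4,8)$ and write
\[
\beta=\frac4\kappa\in\Big(\frac12,1\Big),\qquad \alpha=2\beta-1,\qquad d=1-\alpha .
\]
We also fix $\theta\ge0$ and define $p$ by (\ref{p-c}). Then $|2\Ree p|\le1-\beta<\beta$, and
\begin{equation}\label{theta}
\theta=\frac{(\kappa-4)^2}{8\kappa}-\frac{\kappa p^2}2 .
\end{equation}
In Lemma \ref{lem-bound} and Section \ref{S5}, $\beta$ and $p$ are instead free complex parameters. Constants in $\lesssim$ may depend on $\beta$, $p$ and the number $n$ of points, unless we say otherwise.

\subsection{Boundary Minkowski content of chordal SLE}\label{S2.1}
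For a compact subset $K$ of the real line or of the unit circle, let
\[
\Cont(K)=\lim_{r\to0^+}r^{d-1}\,|\{x:\dist(x,K)\le r\}|,
\]
where $|\cdot|$ is length on the line or circle.

Let $\eta$ be a chordal SLE$_\kappa$ in $\HH$ from $0$ to $\infty$, with driving function $W$, Loewner maps $g_t$ and filtration $(\F_t)$. Let $\tau_x$ be the time at which $x>0$ is hit or swallowed. For $0<x<y$ we have (\cite[Section 6.7]{Law})
\begin{equation}\label{hit}
\PP[\eta\cap[x,y]\ne\emptyset]=\alpha C_0\int_0^{1-x/y}u^{\alpha-1}(1-u)^{-\beta}du,\qquad C_0=\frac{\Gamma(\beta)}{\Gamma(2\beta)\Gamma(1-\beta)}.
\end{equation}
We use the following results of \cite[Section 6]{Zhan}. Almost surely there is an atomless measure with support $\eta\cap[0,\infty)$ whose mass on each compact interval $K$ is $\Cont(\eta\cap K)$. Under a conformal map $f$ it transforms with the factor $|f'|^d$. Its mean density is $\lim_{r\to0^+} r^{-\alpha}\PP[\eta\cap[x-r,x+r]\neq\emptyset]$, which equals $2^\alpha C_0x^{-\alpha}$.

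Throughout the paper, $\mu$ denotes a Minkowski content measure \emph{divided by} $2^\alpha C_0$. By the domain Markov property (DMP), for a stopping time $\tau$,
\begin{equation}\label{N}
\EE[\mu(dx)|\F_\tau]=N_\tau(x)dx\quad\text{on }\{x:\tau<\tau_x\},\qquad N_t(x):=\Big(\frac{g_t'(x)}{g_t(x)-W_t}\Big)^\alpha .
\end{equation}
By \cite[Theorem 1.1]{RZ}, for $0=x_0<x_1<\cdots<x_n$, the probability that $\eta$ comes within distance $r$ of all the $x_j$ is $\lesssim\prod_j(r/(x_j-x_{j-1}))^\alpha$. So by Fatou's lemma, $\EE[\mu^{\otimes n}]$ is locally finite on $\{0<x_1<\cdots<x_n\}$.

The process $\mu(\eta[0,t])$ is continuous and adapted, so its inverse consists of stopping times. Inside an expression $\EE\int\mu(dx)(\cdots)$ we may therefore apply DMP at the time $\tau_x$.

Define probability measures $\PP^x$ by the disintegration $\PP(d\eta)\mu(dx)=N_0(x)dx\,\PP^x(d\eta)$. For a.e.\ $x$ and every stopping time $\tau$,
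\begin{equation}\label{Palm}
\PP^x[E\cap\{\tau<\tau_x\}]=\EE\big[\ind_{E\cap\{\tau<\tau_x\}}N_\tau(x)/N_0(x)\big],\qquad E\in\F_\tau .
\end{equation}
For rational times this is (\ref{N}). The general case follows by approximating $\tau$ from above on events where $N$ stays bounded. (Up to $\tau_x$, $\PP^x$ is the law of SLE$_\kappa(\kappa-8)$; cf.\ \cite{Zhan-decomp}.) Under $\PP^x$ the curve hits $x$ at time $\tau_x$. Since $\mu$ has no atoms, $\PP^x[\tau_x=T]=0$ for any given random time $T$ and a.e.\ $x$.

\subsection{Radial coordinates}
We denote the point $e^{ix}\in\pa\D$ by $x$, and put
\[
S(\zeta)=2\sin(\zeta/2),\qquad c(\zeta)=S'(\zeta)/S(\zeta),\qquad Z_\emptyset(w,v)=S(v-w)^{1-3\beta/2}.
\]
We have $\Ree S(\zeta)>0$ for $0<\Ree\zeta<2\pi$, and
\begin{equation}\label{S}
S(2\pi-\zeta)=S(\zeta),\qquad |S(a+it)|^2=S(a)^2+4\sinh^2(t/2).
\end{equation}

Let $w<v<w+2\pi$, and let $\eta$ be a chordal SLE$_\kappa$ in $\D$ from $w$ to $v$. Until the time $T$ at which it disconnects $0$ from $v$, parametrize $\eta$ so that the conformal radius at $0$ is $e^{-t}$. By \cite{SW}, the covering radial Loewner maps $h_t$, the driving function $W$, and $V_t=h_t(v)$ satisfy
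\begin{equation}\label{radial}
\pa_th_t(x)=2c(h_t(x)-W_t),\qquad dW=\sqrt\kappa\,dB+\kappa\,\pa_w\log Z_\emptyset(W,V)\,dt .
\end{equation}
As $t\uparrow T$, $V_t-W_t$ tends to $0$ if the origin lies to the left of $\eta$, and to $2\pi$ if it lies to the right. We define
\[
F(\eta)=e^{-\theta T}\,\ind\{0\text{ lies to the left of }\eta\}\in[0,1].
\]

\subsection{Conformal loop ensembles}
We need only the outermost loops of CLE$_\kappa$ in $\D$, which we orient counterclockwise. The following standard facts come from the construction in \cite[Sections 4 and 5]{She}, the continuity, reversibility and local finiteness results of \cite{MS}, and the absence of boundary double points of SLE$_\kappa$ for $\kappa<8$. See \cite[Section 2]{GMQ} for a review.
\begin{itemize}
\item[(C1)] The law of the ensemble is conformally invariant. The loops are continuous, and for each $\eps>0$ only finitely many have diameter greater than $\eps$. Exactly one loop $\ell_0$ winds around $0$.
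\item[(C2)] A loop that meets $\pa\D$ does so in more than one point, and visits these points in cyclic order. No boundary point is visited twice, by one loop or by two loops.
\item[(C3)] Let $I=(a_1,a_2)$ be a boundary arc, with complement $I^c$. The ensemble determines a chordal SLE$_\kappa(\kappa-6)$ curve $\eta_I$ from $a_1$ to $a_2$, with force point next to $a_1$ on the side of $I^c$. Its excursions away from $I^c$ trace arcs of distinct loops, each starting at the first point of the loop clockwise from $a_1$. Every loop that meets both $I$ and $I^c$ occurs in this way, and the traced arc contains all its points in $I$. At a stopping time inside an excursion, the rest of the current loop is conditionally a chordal SLE$_\kappa$ in the remaining domain, from the tip to the starting point of the excursion.
\end{itemize}
Put $F(\ell_0)=R^\theta$, and $F(\ell)=0$ for the other loops. Suppose that the remaining domain in (C3) contains $0$ and has conformal radius $e^{-t}$. The current loop $\ell$ then winds around $0$ exactly when $0$ lies to the left of the remaining SLE$_\kappa$. In that case the loop and the SLE cut out the same component around $0$. Hence $F(\ell)=e^{-\theta t}F(\eta)$, where $\eta$ is the remaining SLE mapped to $\D$ with $0$ fixed.

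\subsection{Some Coulomb gas integrals}
Let $\zeta_1,\dots,\zeta_m\in\C$ have strictly increasing real parts, and give them real charges $e_1,\dots,e_m$. Using principal branches, define
\begin{equation}\label{Phi}
\Phi_0=\prod_{j<k}S(\zeta_k-\zeta_j)^{2\beta e_je_k},\qquad \Phi=\Phi_0\exp\Big(-2ip\sum_je_j\zeta_j\Big).
\end{equation}
In the \emph{periodic case}, $S$ is as above and $\Ree(\zeta_m-\zeta_1)<2\pi$. In the \emph{flat case}, we take $S(\zeta)=\zeta$, $c(\zeta)=1/\zeta$ and $p=0$.

We put positive charges at real points. In each gap between consecutive points we put a charge $-1$ at $s_j=u_j+it_j$, where $u_j$ is a point of the gap. We then integrate $\Phi$ over all $t_j\in\R$. With $\ux=(x_1,\dots,x_n)$, this defines three functions.
\begin{itemize}
\item $X_n(w;\ux)$ is the flat integral for $w<x_1<\cdots<x_n$, with charge $\frac12$ at $w$ and $1$ at each $x_j$. There are $n$ gaps.
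\item $Z_n(w,v;\ux)$ is the periodic integral for $w<x_1<\cdots<x_n<v<w+2\pi$, with charge $\frac12$ at $w$ and $v$, and $1$ at each $x_j$. There are $n+1$ gaps; the interval $(v,w+2\pi)$ is not one of them.
\item $Y_n(\ux)$ is the periodic integral for $x_1<\cdots<x_n<x_1+2\pi$, with charge $1$ at each $x_j$. There are $n$ gaps, including $(x_n,x_1+2\pi)$.
\end{itemize}
Gap $j$ is the one that starts at $x_j$, and gap $0$ starts at $w$. Its length is denoted by $\delta_j$.

\begin{Lemma}\label{lem-bound}
Let $\Ree\beta>0$, and let $r_j$ be the minimum of $|S(s_j-y)|$ over the positively charged points $y$. For $X_n$ and $Y_n$,
\[
|\Phi_0|\lesssim\prod_jr_j^{-2\Ree\beta}.
\]
For $Z_n$ the same bound holds with the extra factor $S(v-w)^{\Ree\beta/2}$. The constant depends only on $n$ and $\beta$, and is locally bounded in $\beta$.
\end{Lemma}
\begin{proof}
Each $S(\zeta_k-\zeta_j)$ has positive real part, so we may replace $\beta$ by $\Ree\beta$. For a list $\underline y$ of real points, let
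\[
D(\underline y)=\frac{\prod_{j<k}S(y_k-y_j)\prod_{j<k}S(s_k-s_j)}{\prod_{j,k}S(s_j-y_k)}.
\]
If there are as many $y_k$ as $s_j$, Cauchy's identity gives $D=\pm\det[1/S(s_j-y_k)]$. In the flat case with one more $y_k$, the same holds after adding a row of ones. In both situations $|D|\lesssim\prod_jr_j^{-1}$. For $X_n$, $Z_n$ and $Y_n$, $|\Phi_0|$ equals respectively
\[
|D(\ux)D(w,\ux)|^\beta,\qquad S(v-w)^{\beta/2}|D(w,\ux)D(\ux,v)|^\beta,\qquad |D(\ux)|^{2\beta}.\qedhere
\]
\end{proof}

By (\ref{S}), the periodic integrals converge when $|2\Ree p|<\Ree\beta$, and the flat one converges when $\beta>\frac12$. By Cauchy's theorem they do not depend on the choice of the $u_j$. We normalize them by
\begin{equation}\label{norm}
G_n=\frac{X_n}{b_1^n},\quad \Psi_n=\frac{Z_n}{b_0b_1^nZ_\emptyset},\qquad b_0=\frac{2\pi\Gamma(2\beta-1)}{\Gamma(\beta)^2},\quad b_1=\frac{2\pi\Gamma(3\beta-1)}{\Gamma(\beta)\Gamma(2\beta)}.
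\end{equation}
Note that $G_0=1$, and that $G_n$ is translation invariant and homogeneous of degree $-n\alpha$.

\begin{Lemma}\label{lem-limit}
\begin{enumerate}
\item[(i)] $|G_n|\lesssim\prod_j\delta_j^{-\alpha}$ and $|\Psi_n|\lesssim S(v-w)^\alpha\prod_j\delta_j^{-\alpha}$.
\item[(ii)] If $x_1-w\to0$ while $w$ and the other points converge to distinct limits, then $(x_1-w)^\alpha G_n\to G_{n-1}(w;x_2,\dots,x_n)$ and $(x_1-w)^\alpha\Psi_n\to\Psi_{n-1}(w,v;x_2,\dots,x_n)$.
\item[(iii)] $\Psi_0\to1$ as $v-w\to0$. If $n\ge1$, $v-w\to0$, $\frac{v-x_1}{v-w}\to0$, and $\delta_1,\dots,\delta_n$ stay comparable to one another, then
\[
\Psi_n(w,v;\ux)=G_n(0;v-x_n,\dots,v-x_1)+o\big((v-x_1)^{-n\alpha}\big).
\]
\item[(iv)] As $w\to x_0$ and $v\to x_0+2\pi$, locally uniformly in $(x_0,\ux)$,
\[
S(v-w)^{-\alpha}\Psi_n(w,v;\ux)\to b_0^{-1}b_1^{-n}e^{-2\pi ip}\,Y_{n+1}(x_0,\ux).
\]
\end{enumerate}
\end{Lemma}
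\begin{proof}
Take $u_j$ to be the midpoint of its gap, and substitute $t_j=\delta_j\xi_j$. By Lemma \ref{lem-bound}, (\ref{S}) and $|2\Ree p|<\beta$, the new integrand is
\[
\lesssim\prod_j\delta_j^{-\alpha}(1+\xi_j^2)^{-\beta},
\]
times $S(v-w)^{\beta/2}$ in the case of $Z_n$. This proves (i). It also allows us to take the other limits for fixed $\xi_j$, by dominated convergence.

Suppose that the diameter of a group of charges becomes negligible compared with its distance from the other charges. In the limit, the group then interacts with them as one point carrying its total charge. We combine this observation with the beta integral
\[
\int_\R(\tfrac12+i\xi)^{-a}(\tfrac12-i\xi)^{-a'}d\xi=\frac{2\pi\Gamma(a+a'-1)}{\Gamma(a)\Gamma(a')}.
\]

In (ii), the group $w,s_0,x_1$ has total charge $\frac12$, and its internal factors integrate to $(b_1+o(1))\delta_0^{-\alpha}$.

In (iii), we may assume that the ratios of $\delta_1,\dots,\delta_n$ converge. The group $x_1,s_1,\dots,x_n,s_n,v$ has total charge $\frac12$. After the reflection $\zeta\mapsto v-\zeta$, its internal factors are asymptotic to the integrand of $X_n(0;v-x_n,\dots,v-x_1)$. What remains are the charges $\frac12,-1,\frac12$ at $w,s_0,v$. They contribute $(b_0+o(1))(v-w)^{1-3\beta/2}$, which is asymptotic to $b_0Z_\emptyset$.

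In (iv), $S(\zeta-w)S(v-\zeta)\to S(\zeta-x_0)^2$ and $\frac12(w+v)\to x_0+\pi$, which gives the claim.
\end{proof}

\begin{Lemma}\label{lem-mart}
For chordal SLE$_\kappa$ in $\HH$ and in $\D$ respectively, the processes
\begin{equation}\label{M}
\prod_{j=1}^ng_t'(x_j)^\alpha\,G_n(W_t;g_t(\ux))\qquad\text{and}\qquad e^{-\theta t}\prod_{j=1}^nh_t'(x_j)^\alpha\,\Psi_n(W_t,V_t;h_t(\ux))
\end{equation}
are local martingales, up to the times $\tau_{x_1}$ and $\tau_{x_1}\wedge T$.
\end{Lemma}
\begin{proof}
In (\ref{Phi}), let $\zeta_1=w$ have charge $\frac12$ and let the other charges be arbitrary. Put $\Delta(e)=\beta e^2+(\beta-1)e$ and
\[
\mathcal D=\frac\kappa2\pa_w^2+\sum_{j\ge2}\big(2c(\zeta_j-w)\pa_{\zeta_j}+2\Delta(e_j)c'(\zeta_j-w)\big).
\]
Let $\epsilon=1$ in the periodic case and $\epsilon=0$ in the flat case. We have
\[
c'=-c^2-\frac\epsilon4,\qquad c(a-b)\big(c(a)-c(b)\big)=-c(a)c(b)-\frac\epsilon4 .
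\]
When we expand $\mathcal D\Phi/\Phi$ with these identities, all non-constant terms cancel, and
\[
\mathcal D\Phi=\Big(\frac{\epsilon(1-4Q^2)}{2\kappa}-\frac{\kappa p^2}2\Big)\Phi,\qquad Q=\sum_{j\ge1}e_j .
\]
Since $\Delta(-1)=1$, the term belonging to $s_j$ is $\pa_{s_j}(2c(s_j-w)\Phi)$, whose integral vanishes. We may differentiate under the integral with the $u_j$ held fixed. So $X_n$ and $Z_n$ satisfy the same equation, with the sum in $\mathcal D$ restricted to the real points. Note that $\Delta(1)=\alpha$.

For $X_n$ the eigenvalue is $0$, and the first claim follows from It\^o's formula. For $Z_n$ we have $Q=0$. The function $Z_\emptyset$ is also of the form (\ref{Phi}), with $p=0$ and charge $\frac{\kappa-6}4$ at $v$, so that $Q=\frac{\kappa-4}4$. Moreover $\Delta(\frac{\kappa-6}4)=\Delta(\frac12)$. By (\ref{theta}), the eigenvalue of $Z_n$ exceeds that of $Z_\emptyset$ by $\theta$. The second claim now follows from (\ref{radial}) and It\^o's formula for $Z_n/Z_\emptyset$.
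\end{proof}

\section{Multi-point Green's Function of Chordal SLE}\label{S3}
In this section we identify $G_n$ and $\Psi_n$ with Green's functions.

\begin{Theorem}\label{thm-chordal}
\begin{enumerate}
\item[(i)] For chordal SLE$_\kappa$ in $\HH$ from $0$ to $\infty$, the measure $\EE[\mu^{\otimes n}]$ has density $G_n(0;\ux)$ on $\{0<x_1<\cdots<x_n\}$. Moreover, $G_n\ge\prod_j\delta_j^{-\alpha}$.
\item[(ii)] For chordal SLE$_\kappa$ in $\D$ from $w$ to $v$, the measure $\EE[F(\eta)\mu^{\otimes n}]$ has density $\Psi_n(w,v;\ux)$ on $\{w<x_1<\cdots<x_n<v\}$. For $n=0$ this means that $\EE[F(\eta)]=\Psi_0(w,v)$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
Both parts are proved by induction on $n$. We run the curve under $\PP^{x_1}$ until it hits $x_1$, where Lemma \ref{lem-limit} (ii) removes one point. The martingales are unbounded, but they are dominated by an increasing process, and the induction hypothesis shows that its final value is integrable.
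\end{Remark}

\begin{proof}[Proof of Theorem \ref{thm-chordal}]
(i) The case $n=0$ is trivial. Assume the statement for $n-1$. Let $\tau=\tau_{x_1}$, let $M$ be the first process in (\ref{M}), and let $M'$ be the same process for the points $x_2,\dots,x_n$. By DMP at $\tau$ and conformal covariance, $\EE[\mu^{\otimes n}]$ has density
\begin{equation}\label{recursion}
N_0(x_1)\,\EE^{x_1}[M'_\tau].
\end{equation}
This is finite for a.e.\ $\ux$, by Section \ref{S2.1}. Fix such an $\ux$, and put
\[
\Upsilon_t=\prod_{j=2}^n\Big(\frac{g_t'(x_j)}{g_t(x_j)-g_t(x_{j-1})}\Big)^\alpha .
\]
With $y_j=g_t(x_j)-W_t$, the logarithmic derivative of the $j$-th fraction is $\frac2{y_jy_{j-1}}-\frac2{y_j^2}>0$. So $\Upsilon$ increases. Since $g_t(x_1)\to W_\tau$ as $t\uparrow\tau$, the lower bound for $G_{n-1}$ gives $\Upsilon_{\tau-}\le M'_\tau$. By Lemma \ref{lem-limit} (i),
\begin{equation}\label{dominate}
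|M_t|/N_t(x_1)\lesssim\Upsilon_t\le\Upsilon_{\tau-}\in L^1(\PP^{x_1}),\qquad t<\tau .
\end{equation}
Let $\sigma_k=k\wedge\inf\{t:g_t(x_1)-W_t\le1/k\}$. Then $\sigma_k<\tau$, $\sigma_k\uparrow\tau$, and $N(x_1)\Upsilon$ is bounded on $[0,\sigma_k]$. By Lemma \ref{lem-mart} and (\ref{Palm}),
\[
M_0=\EE[M_{\sigma_k}]=N_0(x_1)\,\EE^{x_1}[M_{\sigma_k}/N_{\sigma_k}(x_1)].
\]
By Lemma \ref{lem-limit} (ii), the last ratio tends to $M'_\tau$. By (\ref{dominate}), $M_0=G_n(0;\ux)$ therefore equals (\ref{recursion}). Since $M'_\tau\ge\Upsilon_0$, the lower bound holds for a.e.\ $\ux$, and then for all $\ux$ by continuity.

(ii) By Lemma \ref{lem-limit} (i) and (iii), $\Psi_0$ is bounded, tends to $1$ as $v-w\to0$, and tends to $0$ as $v-w\to2\pi$. Optional stopping gives the case $n=0$.

Assume the statement for $n-1$. Now let $M$ be the second process in (\ref{M}), and $M'$ the same process for $x_2,\dots,x_n$. We transport $N$, $\Upsilon$ and $\PP^x$ from $\HH$ to $\D$, including the deterministic Jacobian factors. The function $S(v-w)^\alpha\prod_{j=0}^nS(\delta_j)^{-\alpha}$ is M\"obius covariant, with weight $\alpha$ at each $x_j$ and weight $0$ at $w$ and $v$. In $\HH$ it becomes $\prod_{j=0}^{n-1}\delta_j^{-\alpha}$. Since $S(\delta)\le\delta$, Lemma \ref{lem-limit} (i) gives
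\begin{equation}\label{dominate2}
\frac{|M_t|}{N_t(x_1)}\lesssim\Big(\frac{S(\delta_0(t))}{\delta_0(t)}\Big)^\alpha\Upsilon_t\le\Upsilon_t,\qquad \delta_0(t)=h_t(x_1)-W_t .
\end{equation}
Localizing as in (i), and also before $T$, we get for a.e.\ $\ux$
\begin{equation}\label{M0}
M_0=N_0(x_1)\,\EE^{x_1}\Big[\lim_{t\uparrow\tau\wedge T}M_t/N_t(x_1)\Big],
\end{equation}
provided that the limit exists. We have $\PP^{x_1}[\tau=T]=0$. On $\{\tau<T\}$ the limit is $M'_\tau$ by Lemma \ref{lem-limit} (ii).

Suppose that $T<\tau$. Use half-plane coordinates with the tip at $0$ and $v$ at $\infty$. As $t\uparrow T$, the image $z_t$ of the origin tends to $0$, while the images of the $x_j$ tend to distinct positive numbers. Seen from $z_t$, each of the gaps $1,\dots,n$ thus has harmonic measure comparable to $\Imm z_t$, and $(0,\infty)$ has harmonic measure at least $\Imm z_t/(\pi|z_t|)$. Hence in radial coordinates $\delta_1,\dots,\delta_n$ stay comparable, and
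\[
\frac{V_t-h_t(x_1)}{V_t-W_t}\to0 .
\]
If the origin lies to the right, then $\delta_0(t)\to2\pi$, and $M_t\to0$ by (\ref{dominate2}).

If the origin lies to the left, then Lemma \ref{lem-limit} (iii) applies. Let $\ha G_n(w,v;\ux)$ be the continuous density of $\EE[\mu^{\otimes n}]$ in $\D$. By (i), the reversibility of SLE$_\kappa$ (\cite{MS}), and reflection symmetry,
\[
\ha G_n(w,v;\ux)=\prod_j|\psi'(x_j)|^\alpha\,G_n(0;\psi(x_n),\dots,\psi(x_1)),\qquad\psi(x)=\frac{S(v-w)S(v-x)}{S(x-w)}.
\]
In the regime of Lemma \ref{lem-limit} (iii), $|\psi'(x_j)|\to1$ and $\psi(x_j)/(v-x_j)\to1$. Thus $\Psi_n/\ha G_n\to1$. Put $\ha M_t=\prod_jh_t'(x_j)^\alpha\ha G_n(W_t,V_t;h_t(\ux))$. This is the process of part (i) transported to $\D$. It is continuous at $T<\tau$, and $\ha M_T$ is the density of $\EE[\mu^{\otimes n}|\F_T]$ at $\ux$.

We have shown that $M_t\to F(\eta)\ha M_T$ on $\{T<\tau\}$, whichever side the origin is on. So (\ref{M0}) and (\ref{Palm}) give
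\[
\Psi_n(w,v;\ux)=N_0(x_1)\,\EE^{x_1}[\ind_{\{\tau<T\}}M'_\tau]+\EE[\ind_{\{T<\tau\}}F(\eta)\ha M_T].
\]
By DMP and the induction hypothesis, the two terms are the densities of the parts of $\EE[F(\eta)\mu^{\otimes n}]$ on which $\tau_{x_1}<T$ and $\tau_{x_1}>T$, respectively.
\end{proof}

\section{Multi-point Green's Function of the Loop}\label{S4}
We now pass from chordal SLE to CLE. Our aim is the following theorem.

\begin{Theorem}\label{thm-loop}
Almost surely, for every loop $\ell$, the normalized Minkowski content measure $\mu_\ell$ of $\ell\cap\pa\D$ exists, is atomless, and has support $\ell\cap\pa\D$. For $n\ge1$, the measure $\EE[R^\theta\mu_{\ell_0}^{\otimes n}]$ has density
\[
-2\cos(\pi\beta)\,b_1^{-n}\,e^{-2\pi ip}\,Y_n(\ux)\qquad\text{on }\{x_1<\cdots<x_n<x_1+2\pi\}.
\]
\end{Theorem}

\begin{Remark}
Seen from a typical boundary point, a loop is a limit of chordal SLE curves whose endpoints merge. This is the familiar SLE bubble (cf.\ \cite{Zhan-bubble,Cai}). Together with Lemma \ref{lem-limit} (iv), it determines the density up to one constant. The next lemma supplies that constant.
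\end{Remark}

\begin{Lemma}\label{lem-one}
The first assertion of Theorem \ref{thm-loop} holds. For an arc $I=(a_1,a_2)$, we have on $I$
\[
\EE\Big[\sum_{\ell:\,\ell\cap I^c\ne\emptyset}\mu_\ell(dx)\Big]=C_1\Big(\frac{S(a_2-a_1)}{S(x-a_1)S(a_2-x)}\Big)^\alpha dx,\qquad C_1=\frac{\Gamma(\beta)}{\Gamma(2-2\beta)\Gamma(3\beta-1)}.
\]
\end{Lemma}
\begin{proof}
By conformal covariance we may work in $\HH$ with $I=(0,\infty)$, where the claimed density is $C_1x^{-\alpha}$. Let $W$ and $V\le W$ be the driving function and the force point of $\eta_I$. For $x>0$, put $D=W-V$, $U=g_t(x)-V$ and $u=D/U$. Until $x$ is swallowed,
\[
dD=\sqrt\kappa\,dB+\frac{\kappa-4}Ddt,\qquad dU=\frac{2\,dt}{Uu(1-u)},\qquad d\log g_t'(x)=\frac{-2\,dt}{U^2(1-u)^2}.
\]
In particular $U_t^2\ge x^2+16t$. The point $x$ is swallowed when $u$ reaches $1$.

Fix $\eps>0$ and set $\sigma_0'=0$. Let $\sigma_j$ be the first time after $\sigma_{j-1}'$ at which $D=\eps$, and $\sigma_j'$ the first time after $\sigma_j$ at which $D=0$. No point $x\ge2\eps$ is hit or swallowed while $D\le\eps$. By (C3), a loop that meets both $I^c$ and $[2\eps,\infty)$ is the current loop at exactly one time $\sigma_j$. It meets $[2\eps,\infty)$ only after that time, when it is the image under $g_{\sigma_j}^{-1}$ of a chordal SLE$_\kappa$ from $W_{\sigma_j}$ to $V_{\sigma_j}$.

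This SLE a.s.\ avoids any given boundary point other than its endpoints. So the intersection of the loop with $[2\eps,\infty)$ is a compact subset of the interval on which $g_{\sigma_j}$ is analytic. By Section \ref{S2.1}, it carries an atomless Minkowski content measure with full support. By (C2), countably many choices of $I$ and $\eps$ cover all boundary points of all loops. This proves the first assertion.

By (\ref{N}) and M\"obius covariance, the density that we want to compute is, for $x\ge2\eps$,
\begin{equation}\label{sum-K}
\sum_{j\ge1}\EE[K^{(1)}_{\sigma_j}],\qquad\text{where}\quad K^{(i)}_t=\Big(\frac{g_t'(x)}{U_t}\Big)^\alpha f_i(u_t),\quad f_1(u)=\Big(\frac u{1-u}\Big)^\alpha .
\end{equation}
Here $K^{(i)}$ is set to $0$ once $x$ is swallowed. By It\^o's formula, $K^{(i)}$ has no drift while $0<u<1$ if $f_i$ solves
\[
f''+\Big(\frac{2-2\beta}u-\frac\beta{1-u}\Big)f'-\frac{\alpha\beta}{u(1-u)^2}f=0 .
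\]
The function $f_1$ is a solution. Reduction of order gives a second one,
\[
f_2(u)=\alpha C_1f_1(u)\int_u^1s^{-2\beta}(1-s)^{3\beta-2}ds,
\]
which is bounded and vanishes at $1$. Near $u=0$, the integral is the sum of the constant
\[
\frac{\Gamma(1-2\beta)\Gamma(3\beta-1)}{\Gamma(\beta)}=-\frac1{\alpha C_1}
\]
and $u^{-\alpha}$ times an analytic function with value $1/\alpha$ at $0$. Hence $f_1+f_2$ is analytic at $0$, with value $C_1$.

It follows that $K^{(1)}+K^{(2)}$ is a bounded martingale on each interval $[\sigma_{j-1}',\sigma_j]$, and $K^{(2)}$ is a bounded martingale on each interval $[\sigma_j,\sigma_j']$. Since $K^{(1)}$ vanishes at $\sigma'_{j-1}$,
\[
\EE[K^{(2)}_{\sigma'_{j-1}}]=\EE[K^{(1)}_{\sigma_j}]+\EE[K^{(2)}_{\sigma_j'}].
\]
We have $\sigma_j'\to\infty$ and $K^{(2)}_t\lesssim(x^2+16t)^{-\alpha/2}$. So the sum in (\ref{sum-K}) telescopes to $K^{(2)}_0=C_1x^{-\alpha}$.
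\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-loop}]
Fix an arc $I_0=(a_1,a_2)$ and a compact arc $K\subset I_0$. Let $\varphi\ge0$ be continuous, with compact support in $\{x_1<\cdots<x_n<x_1+2\pi\}$, and vanishing for $x_1\notin K$. For a loop $\ell$ and $x\in K$, put
\begin{align*}
H_0(\ell,x)&=\ind\{\ell\cap I_0^c\ne\emptyset\},\\
H_1(\ell,x)&=F(\ell)\int\varphi(x,x_2,\dots,x_n)\,\mu_\ell(dx_2)\cdots\mu_\ell(dx_n),\\
k_0(x)&=C_0\Big(\frac{S(a_2-a_1)}{S(x-a_1)S(a_2-x)}\Big)^\alpha,\\
k_1(x)&=b_0^{-1}b_1^{1-n}e^{-2\pi ip}\int(\varphi Y_n)(x,x_2,\dots,x_n)\,dx_2\cdots dx_n .
\end{align*}
Write $\langle H\rangle=\EE\sum_\ell\int_KH(\ell,x)\mu_\ell(dx)$.

Divide the circle into $2^m$ equal arcs, and let $I$ be the arc containing $x$. For $x\in\ell$, let $E_{m,\eps}(\ell,x)$ be the event that $\ell$ meets $I^c$, and that the hull of $\eta_I$ has diameter at most $\eps$ at the time $\tau_x$ when $\eta_I$ hits $x$. We claim that for each $\eps>0$,
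\begin{equation}\label{small}
\ind_{E_{m,\eps}(\ell,x)}\to1\quad\text{as }m\to\infty,\quad\text{for $\mu_\ell$-a.e.\ }x .
\end{equation}
Indeed, all but countably many $x\in\ell\cap\pa\D$ are limit points of $\ell\cap\pa\D$ from both sides. For such $x$, the starting point $o_m$ of the excursion that traces $\ell$ tends to $x$. By continuity and (C2), the arc of $\ell$ from $o_m$ to $x$ shrinks to $x$. The earlier excursions of $\eta_I$ belong to other loops that meet the boundary arc $[o_m,x]$. No other loop contains $x$, so by (C1) their largest diameter tends to $0$. Since $\eta_I[0,\tau_x]$ meets the circle only in $[o_m,x]$, its hull shrinks to $x$. This proves (\ref{small}).

For each of the arcs $I$ we apply (C3) at the times $\tau_x$, as in Section \ref{S2.1}. On $E_{m,\eps}$, the normalized radial Loewner map sends the rest of $\ell$ to a chordal SLE$_\kappa$ from some point $w$ to some point $v$. As $\eps\to0$ we have $w\to x$ and $v\to x+2\pi$, and the map tends to the identity, together with its derivative, away from $x$. These convergences are uniform over the possible hulls. By (\ref{hit}), Theorem \ref{thm-chordal} (ii) and Lemma \ref{lem-limit} (iv), on $E_{m,\eps}$,
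\[
\EE\big[H_i(\ell,x)\,\big|\,\eta_I[0,\tau_x]\big]=S(v-w)^\alpha\big(k_i(x)+o(1)\big),\qquad i=0,1 .
\]
Here $o(1)$ is bounded by a deterministic quantity that does not depend on $m$ or $x\in K$ and tends to $0$ with $\eps$. Since $k_0$ is bounded below on $K$,
\[
\big|\langle\ind_{E_{m,\eps}}H_1\rangle-\langle\ind_{E_{m,\eps}}H_0\,k_1/k_0\rangle\big|\le o(1)\langle H_0\rangle .
\]
By Lemma \ref{lem-one}, $\langle H_0\rangle<\infty$. By (\ref{small}) and Fatou's lemma, $\langle H_1\rangle<\infty$ as well. We let $m\to\infty$ using dominated convergence, and then let $\eps\to0$. Lemma \ref{lem-one} gives
\[
\langle H_1\rangle=\langle H_0\,k_1/k_0\rangle=\frac{C_1}{C_0}\int_Kk_1(x)dx .
\]
This is the theorem, because
\[
\frac{C_1b_1}{C_0b_0}=\frac{\Gamma(\beta)\Gamma(1-\beta)}{\Gamma(2\beta-1)\Gamma(2-2\beta)}=\frac{\sin(\pi(2\beta-1))}{\sin(\pi\beta)}=-2\cos(\pi\beta).\qedhere
\]
\end{proof}

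\section{Integrals of the Green's Functions}\label{S5}
This section is deterministic. The parameters range over the convex domain
\[
\Omega=\{(\beta,p)\in\C^2:|2\Ree p|<\Ree\beta<1\}.
\]
Define
\[
m_n(p)=\Big(\frac{\Gamma(\beta)}{2\pi\Gamma(1-\beta)}\Big)^n\int_{0<x_1<\cdots<x_n<2\pi}Y_n(\ux)\,d\ux .
\]
Lemma \ref{lem-bound}, (\ref{S}) and the inequality $\delta^2+t^2\ge\delta|t|$ give $|Y_n|\lesssim\prod_j\delta_j^{-\Ree\beta}$, locally uniformly in $\Omega$. So $m_n$ is holomorphic on $\Omega$.

Consider the equation
\begin{equation}\label{ODE}
\chi''=(p^2+\lambda e^{\beta y}-e^y)\chi .
\end{equation}
For $0<\Ree\beta<1$ and $2\Ree p>-\Ree\beta$, it has the solution
\begin{equation}\label{chi}
\chi_p(y)=\sum_{k,n\ge0}(-1)^kc_{k,n}\lambda^ne^{(p+k+n\beta)y},\qquad c_{k,n}=\frac{c_{k-1,n}+c_{k,n-1}}{(k+n\beta)(k+n\beta+2p)}.
\end{equation}
Here $c_{0,0}=1$, and coefficients with a negative index are $0$. Since $|c_{k,n}|\le C^{k+n}/((k+n)!)^2$ with $C$ locally bounded, $\chi_p$ is entire in $y$ and $\lambda$, and holomorphic in $\beta$ and $p$. For real $\lambda$ and $\beta$, define $\E_p(\lambda)$ by (\ref{E-def}). We are going to compare the $m_n$ with its Taylor coefficients.

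\begin{Theorem}\label{thm-sum}
The limit (\ref{E-def}) exists and extends to a holomorphic function of $(\lambda,\beta,p)\in\C\times\Omega$. On this domain,
\begin{equation}\label{sum}
e^{-2\pi ip}\sum_{n\ge1}m_n(p)\lambda^n=\frac{\sin(2\pi p)}{2p}\,\E_p(\lambda)-\cos(2\pi p).
\end{equation}
\end{Theorem}

\begin{Remark}
Although SLE requires $\beta>\frac12$, we prove (\ref{sum}) for small $\beta$ and then continue analytically. For small $\beta$, each vertical contour can be pushed onto the point at its left. This produces a gas of dipoles pointing up or down, and Cauchy's theorem decouples the two kinds. The resulting factorization satisfies a functional equation that has only one solution.
\end{Remark}

\begin{Definition}
Let $\beta\in(0,\frac14)$ be irrational, and put $q=e^{i\pi\beta}$. A formal power series $A(\lambda,p)=1+\sum_{n\ge1}a_n(p)\lambda^n$ is \emph{admissible} if it has the following properties.
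\begin{itemize}
\item[(A1)] $\displaystyle a_1(p)=\frac{\Gamma(\beta)\Gamma(1-2\beta)\Gamma(\beta+2p)}{\Gamma(1-\beta)\Gamma(1-\beta+2p)}$.
\item[(A2)] Each $a_n$ is holomorphic on $\{2\Ree p>-\beta\}$, is bounded on $\{\Ree p\ge0\}$, and is $O(p^{n(2\beta-1)})$ as $p\to+\infty$ along the real axis.
\item[(A3)] For $|2\Ree p|<\beta$, the quantum Wronskian relation holds:
\[
e^{2\pi ip}A(q\lambda,p)A(q^{-1}\lambda,-p)-e^{-2\pi ip}A(q^{-1}\lambda,p)A(q\lambda,-p)=2i\sin(2\pi p).
\]
\end{itemize}
\end{Definition}

In the next three lemmas, $\beta\in(0,\frac14)$ is irrational.

\begin{Lemma}\label{lem-unique}
There is at most one admissible series.
\end{Lemma}
\begin{proof}
Suppose that two admissible series agree below order $n$, where $n\ge2$. Let $a$ be the difference of their coefficients of order $n$, and let $\gamma\in(0,1)$ be the fractional part of $n\beta$. By (A3),
\[
a(p)\sin(\pi(\gamma+2p))=a(-p)\sin(\pi(\gamma-2p)).
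\]
The function $f(p)=a(p)\Gamma(1-\gamma+2p)/\Gamma(\gamma+2p)$ is holomorphic in a neighborhood of $\{\Ree p\ge0\}$. By the reflection formula, $f(p)=f(-p)$ near the imaginary axis. So $f$ extends to an even entire function. By (A2) it has polynomial growth, and is thus a polynomial. As $p\to+\infty$, $f(p)=O(p^{n(2\beta-1)+1-2\gamma})\to0$, because $n(2\beta-1)<-1$. Hence $f=0$.
\end{proof}

\begin{Lemma}\label{lem-factor}
There is an admissible series $A$ such that
\begin{equation}\label{factor}
1+\sum_{n\ge1}m_n(p)\lambda^n=A(q^{-1}\lambda,p)\,A(q\lambda,-p),\qquad|2\Ree p|<\beta .
\end{equation}
\end{Lemma}
\begin{proof}
By Lemma \ref{lem-bound} and (\ref{S}), the integrand of $Y_n$ satisfies
\begin{equation}\label{sinh}
|\Phi_0|\lesssim\prod_j|\sinh(t_j/2)|^{-2\beta}
\end{equation}
for every choice of the $u_j$. Since $2\beta<1$, dominated convergence lets us send $u_j\downarrow x_j$. The integrand becomes
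\begin{equation}\label{dipole}
\prod_jq^{-\operatorname{sgn}t_j}\,|2\sinh(t_j/2)|^{-2\beta}e^{-2pt_j}\prod_{j<k}U(x_k-x_j;t_j,t_k),
\end{equation}
where, for $0<x<2\pi$,
\[
U(x;t,t')=\frac{S(x)^{2\beta}\,S(x+it'-it)^{2\beta}}{S(x+it')^{2\beta}\,S(x-it)^{2\beta}}.
\]
Extend $U$ to be $2\pi$-periodic in $x$. By (\ref{S}),
\begin{equation}\label{U-sym}
U(-x;t',t)=U(x;t,t')=U(-x;-t,-t').
\end{equation}
So (\ref{dipole}) is symmetric in the pairs $(x_j,t_j)$. We may integrate it over all of $((0,2\pi)\times\R)^n$ and divide by $n!$. Let
\[
a_n(p)=\frac1{n!}\Big(\frac{\Gamma(\beta)}{2\pi\Gamma(1-\beta)}\Big)^n\int_{((0,2\pi)\times(0,\infty))^n}\prod_j\frac{e^{-2pt_j}\,dx_jdt_j}{(2\sinh(t_j/2))^{2\beta}}\prod_{j<k}U(x_k-x_j;t_j,t_k).
\]
Property (A1) is a beta integral. Property (A2) follows from (\ref{sinh}), in which the constant does not depend on $p$.

For $\Imm\zeta\ge0$ and $0<\Ree\zeta<2\pi$ we have $\log S(\zeta)=\frac i2(\pi-\zeta)+\log(1-e^{i\zeta})$. Hence, for $t<0<t'$ and $z=e^{ix}$,
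\[
U(x;t,t')=\frac{(1-z)^{2\beta}(1-ze^{t-t'})^{2\beta}}{(1-ze^{-t'})^{2\beta}(1-ze^{t})^{2\beta}}.
\]
As a function of $z$, this is holomorphic in $\D$, continuous on $\overline\D$, and equal to $1$ at $0$.

Fix the signs of the $t_j$ in the integral of (\ref{dipole}). Rotate all $x_j$ with $t_j>0$ by a common angle $\phi$, and average over $\phi$. This does not change the integral. The only factors that depend on $\phi$ are those $U$ that couple a positive $t_j$ with a negative one. Their product is holomorphic in $e^{i\phi}\in\D$ with value $1$ at $0$, so its average is $1$. The integral therefore splits into a part with $t_j>0$ and a part with $t_j<0$. By (\ref{U-sym}), the substitution $(x,t)\mapsto(-x,-t)$ turns the second part into an integral of the first type with $-p$ in place of $p$. Summing over the signs, we get
\[
m_n(p)=\sum_{k=0}^nq^{-k}a_k(p)\,q^{n-k}a_{n-k}(-p),\qquad a_0=1,
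\]
which is (\ref{factor}).

It remains to prove (A3). Return to the original contours, and apply the reflection $\zeta\mapsto-\zeta$ modulo $2\pi$ to all charges. By (\ref{S}), $\Phi_0$ is unchanged. The sum $\sum_j(s_j-x_j)$ is replaced by $\sum_j(x_{j+1}-s_j)=2\pi-\sum_j(s_j-x_j)$, where $x_{n+1}=x_1+2\pi$. Thus
\[
e^{-2\pi ip}m_n(p)=e^{2\pi ip}m_n(-p),\qquad n\ge1 .
\]
Together with (\ref{factor}), this is (A3).
\end{proof}

\begin{Lemma}\label{lem-ODE}
There is an admissible series $\til A$, entire in $\lambda$, such that for real $\lambda$ and $|2\Ree p|<\beta$,
\begin{equation}\label{E-factor}
\frac{\sin(2\pi p)}{2p}\,\E_p(\lambda)-\cos(2\pi p)=e^{-2\pi ip}\big(\til A(q^{-1}\lambda,p)\til A(q\lambda,-p)-1\big).
\end{equation}
\end{Lemma}
\begin{proof}
Put $\zeta=2e^{y/2}$ and $\phi_p=(\zeta/2)^{1/2}\chi_p$. Then (\ref{ODE}) becomes
\[
\frac{d^2\phi_p}{d\zeta^2}+\Big(1+\frac{\frac14-4p^2}{\zeta^2}-\lambda\Big(\frac\zeta2\Big)^{2\beta-2}\Big)\phi_p=0 .
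\]
The perturbation is integrable at infinity, since $\beta<\frac12$. By the Liouville-Green theorem (\cite[Chapter 6, Section 11]{Olver}), there are solutions $\phi^\pm$ with $\phi^\pm\sim e^{\pm i\zeta}$ and $d\phi^\pm/d\zeta\sim\pm ie^{\pm i\zeta}$ as $\zeta\to\infty$ in $|\arg\zeta|\le\frac\pi2$. These asymptotics are locally uniform in $(\lambda,p)$.

Write $\phi_p=\gamma_+(p)\phi^++\gamma_-(p)\phi^-$. Then $\gamma_\mp(p)=\lim_{\rho\to\infty}e^{-\rho}\phi_p(\pm i\rho)$. Inserting (\ref{chi}), we find
\begin{equation}\label{gamma}
\gamma_\mp(p)=e^{\pm i\pi(p+1/4)}\,\frac{\Gamma(1+2p)}{2\sqrt\pi}\,\til A(q^{\pm1}\lambda,p),
\end{equation}
where
\begin{equation}\label{tilA}
\til A(\lambda,p)=\lim_{\rho\to\infty}\frac{\sqrt{2\pi\rho}\,e^{-\rho}}{\Gamma(1+2p)}\sum_{k,n\ge0}c_{k,n}\lambda^n\Big(\frac\rho2\Big)^{2(p+k+n\beta)}.
\end{equation}
The convergence is locally uniform, so $\til A$ is holomorphic for $\lambda\in\C$ and $2\Ree p>-\beta$.

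The Wronskian $\chi_p\chi_{-p}'-\chi_p'\chi_{-p}$ equals $-2p$. Evaluating it and (\ref{E-def}) as $\zeta\to+\infty$ gives
\[
\gamma_-(p)\gamma_+(-p)-\gamma_+(p)\gamma_-(-p)=ip,\qquad\gamma_-(p)\gamma_+(-p)+\gamma_+(p)\gamma_-(-p)=\tfrac12\E_p(\lambda).
\]
Since $\Gamma(1+2p)\Gamma(1-2p)=2\pi p/\sin(2\pi p)$, these identities and (\ref{gamma}) yield (A3) and (\ref{E-factor}).

To check the other properties we compute the coefficients $\til a_n$ of $\til A$. With $s=k+n\beta$, write
\[
c_{k,n}=\frac{\Gamma(1+2p)\,B_{k,n}}{\Gamma(s+1)\Gamma(s+1+2p)},\qquad f(s)=\frac{\Gamma(s)\Gamma(s+2p)}{\Gamma(s+1-\beta)\Gamma(s+1-\beta+2p)}.
\]
Then $B_{k,0}=1$, and $B_{k,n}=B_{k-1,n}+f(s)B_{k,n-1}$ for $n\ge1$. Uniformly in $s\ge\beta$ and $\Ree p\ge0$, we have $|f(s)|\lesssim s^{\beta-1}(s+|p|)^{\beta-1}$. Hence, as $k\to\infty$,
\begin{equation}\label{nested}
B_{k,n}\to B_{\infty,n}=\sum_{0\le k_1\le\cdots\le k_n}\prod_{j=1}^nf(k_j+j\beta),\qquad|B_{\infty,n}|\lesssim(1+|p|)^{n(2\beta-1)},
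\end{equation}
with a constant independent of $p$. For real $p\ge0$, Stirling's formula and Laplace's method give
\[
\sum_{k\ge0}\frac{(\rho/2)^{2(p+s)}}{\Gamma(s+1)\Gamma(s+1+2p)}\sim\frac{e^\rho}{\sqrt{2\pi\rho}},\qquad\rho\to\infty .
\]
The terms are positive, and any fixed number of them is negligible. So (\ref{tilA}) gives $\til a_n(p)=B_{\infty,n}$, first for real $p\ge0$ and then for $\Ree p\ge0$ by analyticity. This proves $\til a_0=1$ and (A2). Property (A1) is Gauss's formula for ${}_2F_1(\beta,\beta+2p;1+2p;1)$.
\end{proof}

\begin{Remark}
The sums (\ref{nested}) are those found with Jack polynomials by Fendley, Lesage and Saleur \cite{FLS} for the boundary sine-Gordon model.
\end{Remark}

\begin{proof}[Proof of Theorem \ref{thm-sum}]
Restrict $(\lambda,\beta,p)$ to a relatively compact convex open subset of $\C\times\Omega$ that contains real points. Choose $y_0$ so large that $|\lambda e^{(\beta-1)y}|\le\frac1{10}$ in the half-strip $\Ree y\ge y_0$, $|\Imm y|\le1$. There we put
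\[
P(y)=e^{y/2}(1-\lambda e^{(\beta-1)y})^{1/2}.
\]
Let $y(\xi)$, $\xi\ge0$, solve $dy/d\xi=1/P(y)$ with $y(0)=y_0$. The $\xi$-derivative of $2e^{y/2}$ is within $\frac1{10}$ of $1$. So $y(\xi)$ stays in the half-strip, depends holomorphically on the parameters, and $|P(y(\xi))|$ is comparable to $1+\xi$.

Let dots denote $\xi$-derivatives. The functions $\psi_\pm=P^{1/2}\chi_{\pm p}$ satisfy
\begin{equation}\label{Liouville}
\ddot\psi+(1+r)\psi=0,\qquad r=-p^2P^{-2}+P^{-3/2}(P^{-1/2})''=O(|P|^{-2}).
\end{equation}
Thus $r=O((1+\xi)^{-2})$. By variation of constants and Gronwall's inequality, $\psi_\pm$ and $\dot\psi_\pm$ are bounded. Since
\begin{equation}\label{energy}
\frac d{d\xi}\big(\psi_+\psi_-+\dot\psi_+\dot\psi_-\big)=-r\big(\dot\psi_+\psi_-+\psi_+\dot\psi_-\big),
\end{equation}
the quantity $\psi_+\psi_-+\dot\psi_+\dot\psi_-$ converges as $\xi\to\infty$, uniformly in the parameters. Its limit is holomorphic.

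For real $\lambda$ and $\beta$, the path $y(\xi)$ is real, $P\sim e^{y/2}$, and $\dot\psi_\pm=P^{-1/2}\chi_{\pm p}'+O(P^{-1})$. So the limit is $\E_p(\lambda)$. By the identity theorem, the extensions obtained on different subsets agree. This proves the first assertion.

For irrational $\beta\in(0,\frac14)$, Lemma \ref{lem-unique} gives $A=\til A$. By (\ref{factor}) and (\ref{E-factor}), the two sides of (\ref{sum}) then have the same coefficients in $\lambda$. These coefficients are holomorphic on $\Omega$, so they agree on all of $\Omega$. The right side is entire in $\lambda$, so the series on the left converges for every $\lambda$.
\end{proof}

\section{Law of the Minkowski Content}\label{S6}
We return to $\beta=4/\kappa$. Recall that $L=\Cont(\ell_0\cap\pa\D)$, and that $R$ is the conformal radius of the component of $\D\setminus\ell_0$ containing $0$.

\begin{Theorem}\label{main}
Let $\kappa\in(4,8)$ and $\theta\ge0$. Define $p$ and $c_\kappa$ by (\ref{p-c}), and let $\E_p$ be the entire function of Theorem \ref{thm-sum} with $\beta=4/\kappa$. Then for every $\lambda\in\C$,
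\begin{equation}\label{main-eq}
\EE\big[R^\theta(e^{\lambda L/c_\kappa}-1)\big]=-2\cos\Big(\frac{4\pi}\kappa\Big)\Big(\frac{\sin(2\pi p)}{2p}\,\E_p(\lambda)-\cos(2\pi p)\Big).
\end{equation}
\end{Theorem}
\begin{proof}
We have $L=2^\alpha C_0\,\mu_{\ell_0}(\pa\D)$. By (\ref{hit}), (\ref{norm}) and (\ref{p-c}),
\[
\frac{2^\alpha C_0}{b_1}=c_\kappa\,\frac{\Gamma(\beta)}{2\pi\Gamma(1-\beta)}.
\]
Since $\mu_{\ell_0}$ has no atoms, Theorem \ref{thm-loop} gives
\[
\frac1{n!}\,\EE[R^\theta(L/c_\kappa)^n]=-2\cos(\pi\beta)\,e^{-2\pi ip}\,m_n(p),\qquad n\ge1 .
\]
Multiply by $\lambda^n$, sum over $n$, and apply Theorem \ref{thm-sum}. The sum and the expectation can be exchanged by monotone convergence for $\lambda\ge0$, and then by dominated convergence for all $\lambda$.
\end{proof}

The case $\theta=0$ gives the law of $L$. Since the law of $R$ is known (\cite{SSW}), the general case gives the law of the pair $(L,R)$.

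\begin{Corollary}\label{cor-6}
For $\kappa=6$, $L$ has the law of $3\Gamma(\frac23)(2\max\{\mathcal N,0\})^{2/3}$, where $\mathcal N$ is a standard normal variable.
\end{Corollary}
\begin{proof}
Take $\theta=0$, so that $\beta=\frac23$, $p=\frac16$ and $c_6=2^{1/3}\Gamma(\frac23)$. Let $\lambda$ be real. Put $z=3^{2/3}e^{y/3}$, $a=3^{2/3}\lambda$ and $\chi=z^{-1/2}f(z)$. Then (\ref{ODE}) becomes $f''=(a-z)f$. By (\ref{chi}), $\chi_{-p}$ and $\chi_p$ correspond to $3^{1/3}f_0$ and $3^{-1/3}f_1$, where $f_0(0)=f_1'(0)=1$ and $f_0'(0)=f_1(0)=0$. Explicitly,
\begin{align*}
f_0(z)&=\pi\big(\Bi'(a)\Ai(a-z)-\Ai'(a)\Bi(a-z)\big),\\
f_1(z)&=\pi\big(\Bi(a)\Ai(a-z)-\Ai(a)\Bi(a-z)\big).
\end{align*}
The asymptotics of the Airy functions at $-\infty$ give
\[
\E_{1/6}(\lambda)=\frac13\lim_{z\to\infty}\big(z^{1/2}f_0f_1+z^{-1/2}f_0'f_1'\big)=\frac\pi6\,(\Ai^2+\Bi^2)'(a).
\]
By \cite[Section 9.11]{NIST}, $\Ai^2(a)+\Bi^2(a)=\pi^{-3/2}\int_0^\infty r^{-1/2}e^{ar-r^3/12}dr$. So (\ref{main-eq}) reads
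\[
\EE[e^{\lambda L/c_6}]=\frac12+\frac{\sqrt3}{4\sqrt\pi}\int_0^\infty e^{ar}\,r^{1/2}e^{-r^3/12}\,dr .
\]
The substitution $r=(6x^2)^{1/3}$ shows that the right side equals $\EE[\exp(6^{1/3}a\max\{\mathcal N,0\}^{2/3})]$. Finally, $3^{2/3}6^{1/3}c_6=3\cdot2^{2/3}\,\Gamma(\frac23)$.
\end{proof}

The next formula was first proved in \cite{ASYZ}, using Liouville conformal field theory. No result of that paper was used above, so the agreement is an independent check of (\ref{main-eq}).

\begin{Corollary}\label{cor-touch}
For $\kappa\in(4,8)$ and $\theta\ge0$,
\[
\EE\big[R^\theta\,\ind\{\ell_0\cap\pa\D\ne\emptyset\}\big]=-2\cos\Big(\frac{4\pi}\kappa\Big)\,\frac{\sin(\pi(\kappa-4)p/2)}{\sin(\pi\kappa p/2)}.
\]
\end{Corollary}
\begin{proof}
By Theorem \ref{thm-loop}, the event in question is a.s.\ equal to $\{L>0\}$. So it suffices to let $\lambda\to-\infty$ in (\ref{main-eq}).

Put $\lambda=-\eps^{-\beta}$ and shift $y$ by $\log\eps$. This multiplies $\chi_{\pm p}$ by reciprocal constants, and turns (\ref{ODE}) into
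\[
\chi''=(p^2-P^2)\chi,\qquad P^2=e^{\beta y}+\eps e^y .
\]
For this $P$, (\ref{Liouville}) holds with $|r|\,d\xi\lesssim e^{-\beta y/2}dy$ on $y\ge0$, uniformly in $\eps\in[0,1]$. By (\ref{energy}), the limit of $\psi_+\psi_-+\dot\psi_+\dot\psi_-$ is therefore continuous at $\eps=0$.

For $\eps=0$ the two solutions are $\Gamma(1\pm\nu)\beta^{\pm\nu}J_{\pm\nu}(2e^{\beta y/2}/\beta)$, where $\nu=2p/\beta$. The asymptotics of the Bessel functions give
\[
\lim_{\lambda\to-\infty}\E_p(\lambda)=2p\cot(2\pi p/\beta).
\]
Inserting this in (\ref{main-eq}) proves the formula.
\end{proof}

\end{document}
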